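# Finite-time photon condensation and the Kompaneets limit for the Boltzmann–Compton equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the isotropic Boltzmann equation for photons scattering off thermal electrons, with the exact Klein–Nishina cross section and no cutoff. Every finite initial measure gives a global solution, and every solution converges in total variation to an equilibrium. Every solution with more photons than the Planck distribution forms a Dirac mass at zero energy in finite time. The same holds for the truncated kernel of Cortés and Escobedo with a $C^1$ cutoff. In the non-relativistic limit, solutions with the exact kernel converge to the solution of the Kompaneets equation, uniformly for all times. The mass of their condensate converges to the photon loss of that equation.

## 1. Introduction

### 1.1. The problem and earlier results

Let $x$ be the photon energy in units of the electron temperature, and let $u=x^2f$ be the photon density. The Boltzmann–Compton equation is

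$$\partial_tu(x)=\int_0^\infty b(x,y)\big[u(y)(x^2+u(x))e^{-x}-u(x)(y^2+u(y))e^{-y}\big]dy, \tag{1}$$

with a symmetric kernel $b\ge0$. Put $\pi_\lambda(x)=\lambda x^2/(e^x-\lambda)$. For $0\le\lambda\le1$ these are the Bose–Einstein equilibria. Their mass is at most $M_c=\int\pi_1=2\zeta(3)$.

Kompaneets [K] formally reduced (1) to

$$\partial_tn=\partial_x\big(x^2\partial_xn+(x^2-2x)n+n^2\big). \tag{2}$$

Zel'dovich and Levich [ZL] predicted from (2) that photons condense at $x=0$. This is now well understood for (2). The equation is globally well posed, and its solutions can lose photons through the origin [EHV]. They must do so if their mass exceeds $M_c$ [BILLP].

For the kinetic equation (1), the best results I know are the following.

* **Bounded model kernels.** Escobedo and Mischler [EM] proved well-posedness and convergence to equilibrium; see also [EMV]. For these kernels a condensate cannot form in finite time. They also derived (2) from a family of model kernels, for data below $\pi_1$. Such data never condense.
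* **The non-relativistic kernel.** Chane-Yook and Nouri [CN] proved local existence for small data. Ferrari and Nouri [FN] proved global existence for data below $\pi_1$, and non-existence for data above $\pi_1$.
* **A truncated kernel.** Cortés and Escobedo [CE] truncated the non-relativistic kernel, keeping its singularity at the origin. They constructed global measure solutions for data with an exponential moment. They left open whether a Dirac mass forms in finite time, and how solutions behave as $t\to\infty$.

Thus it was not known whether Compton scattering creates a condensate in finite time at the kinetic level. Nor was it known whether (2) describes (1) once photons are being lost. We answer both questions.

### 1.2. Kernels and solutions

Write

$$P(x,y)=b(x,y)y^2e^{-y},\qquad R(x,y)=b(x,y)(e^{-x}-e^{-y}),$$

$$\nu(x)=\int_0^\infty P(x,y)dy,\qquad \mathcal L\varphi(x)=\int_0^\infty P(x,y)(\varphi(y)-\varphi(x))dy .$$

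Here $P(x,y)$ is the rate of spontaneous scattering from $x$ to $y$.

**The exact kernel $b_\varepsilon$.** Take units with $m_e=c=k_B=1$, and let $\varepsilon^2$ be the electron temperature. Let $k=\varepsilon^2x(1,\omega)$ and $k'=\varepsilon^2y(1,\omega')$ be the photon four-momenta, and $p,p'$ those of the electron. Klein–Nishina scattering off Maxwell–Jüttner electrons gives

$$P(x,y)=\frac{3}{16\pi(2\pi)^{3/2}\varepsilon^3}\,\frac yx\int_{S^2}d\omega'\iint\frac{d^3p}{p^0}\frac{d^3p'}{p'^0}\,X\,e^{-(p^0-1)/\varepsilon^2}\delta^4(p+k-p'-k'), \tag{3}$$

$$X=\frac{p\cdot k}{p\cdot k'}+\frac{p\cdot k'}{p\cdot k}-\sin^2\vartheta .$$

The angle $\vartheta$ is the scattering angle in the rest frame of $p$. With this normalization, $t$ is the usual Compton parameter, up to a factor $1+O(\varepsilon^2)$.

**The truncated kernel of [CE].** For fixed $\theta>0$, and up to a constant factor,

$$b(x,y)=\frac{\Phi(x,y)}{xy}e^{\frac{x+y}2}\int_{-1}^1\frac{1+\mu^2}{q}\exp\Big(-\frac{(x-y)^2}{2\theta q^2}-\frac{\theta q^2}8\Big)d\mu,\qquad q^2=x^2+y^2-2xy\mu. \tag{4}$$

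The cutoff $\Phi:(0,\infty)^2\to[0,1]$ is symmetric and continuous. It equals $1$ on the diagonal and vanishes outside a cone $C^{-1}\le y/x\le C$. Near the origin we take

$$\Phi=\Phi_0(\varsigma),\qquad \varsigma(x,y)=\frac{|x-y|}{\sqrt{xy(x+y)}},$$

where $\Phi_0\in C^1([0,\infty))$ is positive on $[0,\rho)$ and zero on $[\rho,\infty)$. This is the support prescribed in [CE]. The $C^1$ profile is an additional assumption.

**Solutions.** For a finite measure $u_t\ge0$ on $[0,\infty)$, write $u_t=\alpha(t)\delta_0+v_t$ with $v_t(\{0\})=0$. A *solution* is a narrowly continuous family $(u_t)_{t\ge0}$ such that, in the sense of distributions in $t$,

$$\frac d{dt}\int\varphi\,du_t=\int\mathcal L\varphi\,dv_t+\iint_{x<y}R(x,y)(\varphi(x)-\varphi(y))\,v_t(dx)v_t(dy) \tag{5}$$

for all $\varphi\in C_b^1([0,\infty))$ that are constant near $0$.

Both kernels vanish on the axes away from the origin, which is why the atom does not appear on the right. The mass $M=u_t([0,\infty))$ is conserved. The weak solutions of [CE] are solutions in this sense. We write $\|\cdot\|$ for the total variation norm.

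### 1.3. Results

**Theorem 1 (condensation and relaxation).** *Let $b$ be the exact kernel at any temperature, or the truncated kernel (4). Every finite measure $u_0\ge0$ is the initial value of a solution. Every solution, of mass $M$, has the following properties.*

1. *The condensate mass $\alpha(t)$ is nondecreasing.*
2. *For $t\ge0$ and $0<r\le1/2$,*
$$\Big(\int_t^{t+1}v_s((0,r])^2ds\Big)^{1/2}\le Cr^\gamma\log\frac1r. \tag{6}$$
*For the truncated kernel $\gamma=1/4$. For the exact kernel $\gamma=1$, and $C$ depends only on upper bounds for $M$ and $\varepsilon$.*
3. *There is $\lambda\in[0,1]$, positive unless $v_0=0$, such that*
$$\|u_t-\pi_\lambda-\alpha_\infty\delta_0\|\to0\quad(t\to\infty),\qquad \alpha_\infty=M-\textstyle\int\pi_\lambda .$$
4. *If $M>M_c$, then $\alpha(t)>0$ for all sufficiently large $t$.*
5. *For each $m>0$ there is $r>0$, depending only on $m$, $M$ and $b$, such that $u_0([0,r])\ge m$ implies $\alpha(1)>0$.*

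By part 5, smooth data of arbitrarily small mass can condense. When $M<M_c$, such a solution does not converge to the entropy maximizer of mass $M$, which has no atom.

For the second theorem we use the following facts from [EHV] and [BILLP, Section 2]. Let $n_0\ge0$ be bounded and nonzero, with $x^2n_0(x)\to0$ as $x\to\infty$.

* Equation (2), with zero flux at infinity, has a unique nonnegative solution $n\in C([0,\infty);L^1)\cap C^{2,1}((0,\infty)^2)$ that is bounded on bounded time intervals. Its flux tends to $0$ in $L^1_{\rm loc}(dt)$ on $(0,\infty)$ as $x\to\infty$.
* The trace $n_t(0)$ exists for $t>0$, and $\int n_t+\int_0^tn_s(0)^2ds=\int n_0$.
* As $t\to\infty$, $n_t\to\pi_\lambda$ in $L^1$ for some $\lambda\in(0,1]$.

**Theorem 2 (Kompaneets limit).** *Let $n$ be as above, and set*

$$\bar u_t=n_t\,dx+\Big(\int_0^tn_s(0)^2ds\Big)\delta_0 .$$

*Let $u^\varepsilon$ be any solutions with the exact kernels $b_\varepsilon$ such that $u^\varepsilon_0\to n_0\,dx$ narrowly as $\varepsilon\to0$. Then*

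$$\sup_{t\ge0}\sup_{x\ge0}\big|u_t^\varepsilon([0,x])-\bar u_t([0,x])\big|\to0,\qquad \sup_{t\ge0}\int_t^{t+1}\|u^\varepsilon_s-\bar u_s\|\,ds\to0 .$$

*In particular, $u^\varepsilon_t(\{0\})\to\int_0^tn_s(0)^2ds$ uniformly on $[0,\infty)$.*

So the photons lost by (2) are the limit of a true Dirac mass in the number-conserving kinetic equation. Moreover, the limits $\varepsilon\to0$ and $t\to\infty$ commute.

We do not prove uniqueness for (1), or rates of convergence. The theorems apply to every solution. They do not conflict with [FN]: the untruncated non-relativistic kernel grows like $1/x$ as $x\to0$ with $y$ fixed, whereas the exact kernel tends to $0$.

### 1.4. Method

Two arguments carry the proofs.

The first gives (6). A narrow spectral line carries almost no stimulated flux, because $R(x,x)=0$. But it seeds photons just below itself and amplifies them exponentially. We integrate the logarithm of this seed against the solution itself, and bound the errors by the flux. Logarithmic growth functionals are also used by Luo and Liu [LL] for the Nordheim equation, where finite-time condensation goes back to [Lu, EV].

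The second gives Theorem 2. For large data (1) does not preserve order, and its quadratic term is sensitive to concentration. We show that the equation for the distribution function is nevertheless asymptotically monotone at points of contact with a smooth function. This is enough for a comparison argument in the style of Barles and Souganidis [BS]. Viscosity methods for distribution functions were used for bosonic Fokker–Planck equations in [CHR].

## 2. The exact kernel

Fix $\varepsilon_0>0$. Constants in this section are uniform for $0<\varepsilon\le\varepsilon_0$.

We first reduce (3); reductions of this kind are classical [NP]. Put $\mu=\omega\cdot\omega'=1-2s^2$ with $s\in[0,1]$. Write $k-k'=(\Delta,\mathbf Q)$, and set

$$z=\frac{|x-y|}{2s\sqrt{xy}},\qquad w=\varepsilon^2s\sqrt{xy},\qquad \Gamma=\sqrt{(1+z^2)(1+w^2)} .$$

Then $k\cdot k'=2w^2$, $|\Delta|=2zw$ and $|\mathbf Q|=2w\sqrt{1+z^2}$.

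The vector $\bar p=(p+p')/2$ satisfies $\bar p\cdot(k-k')=0$ and $\bar p\cdot\bar p=1+w^2$. Hence

$$(\bar p^0)^2=(1+z^2)(1+w^2+|\mathbf p_\perp|^2),$$

where $\mathbf p_\perp$ is the component of $\mathbf p$ orthogonal to $\mathbf Q$. So $p^0=\bar p^0-\Delta/2$ ranges over $[\Gamma-\Delta/2,\infty)$.

In bipolar coordinates, the measure $\delta^4\,d^3p\,d^3p'/(p^0p'^0)$ becomes $|\mathbf Q|^{-1}dp^0d\psi$, where $\psi$ is the azimuth about $\mathbf Q$. Since $d\omega'=8\pi s\,ds$, we obtain

$$b_\varepsilon(x,y)=\frac{e^{(x+y)/2}}{\varepsilon^3(xy)^{3/2}}K_\varepsilon(x,y),\qquad K_\varepsilon=c_0\int_0^1\frac{\langle X\rangle}{\sqrt{1+z^2}}\,e^{-(\Gamma-1)/\varepsilon^2}ds,\qquad c_0=\frac3{4\sqrt{2\pi}}. \tag{7}$$

In the average $\langle\cdot\rangle$, $\psi$ is uniform and $\bar p^0-\Gamma$ is exponential with mean $\varepsilon^2$. Compton's formula gives

$$1-\cos\vartheta=\frac{1-\mu}{(p^0-\mathbf p\cdot\omega)(p^0-\mathbf p\cdot\omega')},\qquad X=1+\cos^2\vartheta+2w^2(1-\cos\vartheta). \tag{8}$$

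Thus $1\le X\le2+4w^2$, and $K_\varepsilon$ is positive and continuous. It is symmetric because $X$ is invariant under $(p,k)\leftrightarrow(p',k')$. Define the even function

$$K(\xi)=c_0\int_0^1(1+\mu^2)e^{-\xi^2/(8s^2)}ds .$$

**Lemma 3.**

(a) $\nu\le C\varepsilon^{-2}$.

(b) *For $x\le y$, with $\varpi=\sqrt{x/y}+2\varepsilon^2x$,*
$$b_\varepsilon(x,y)e^{-x}\le \frac C{\varepsilon^{3}}\,\frac{x\wedge1}{(y\wedge1)^4}\exp\Big(-\frac{(\log_+(1/\varpi))^2}{4\varepsilon^2}\Big).$$

(c) *For $x,y\le A$ and $\xi=\varepsilon^{-1}\log(y/x)$,*
$$K_\varepsilon\le C_Ae^{-\xi^2/8},\qquad |K_\varepsilon-K(\xi)|\le C_A\varepsilon^2e^{-\xi^2/16},\qquad K_\varepsilon\ge c_{A,B}>0\ \text{ if }|\xi|\le B.$$

(d) $\int\xi^2K\,d\xi=2$ *and* $e^{-\xi^2/8}\le C(1+\xi^2)K(\xi)$.

*Proof.* (a) Computing in the rest frame of $p$, where $p\cdot k'\le p\cdot k$, gives

$$\iint X\,\delta^4\,\frac{d^3p'}{p'^0}\frac{d^3k'}{k'^0}=(p\cdot k)\int_{S^2}\Big(\frac{p\cdot k'}{p\cdot k}\Big)^2X\,d\Omega\le8\pi\,p\cdot k\le16\pi p^0k^0 .$$

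Also $(y/x)\,dy\,d\omega'=d^3k'/(\varepsilon^2k^0k'^0)$. Hence $\nu\le C\varepsilon^{-5}\int e^{-(p^0-1)/\varepsilon^2}d^3p\le C\varepsilon^{-2}$.

(b) Write $z=\sinh a$ and $w=\sinh a'$. Then

$$e^{(y-x)/2}e^{-(\Gamma-1)/\varepsilon^2}=e^{-(G-1)/\varepsilon^2},\qquad G=\Gamma-zw=\cosh(a-a').$$

We have $e^a\ge\sqrt{y/x}$ and $e^{a'}\le1+2w$, so $e^{a-a'}\ge1/\varpi$. Split $e^{-(G-1)/\varepsilon^2}$ into two equal factors. Since $G-1\ge(a-a')^2/2$, one factor is bounded by the exponential in (b). The other is at most $CG^{-4}\le C(1\wedge\tau^2)$, where $\tau=x/y+x^2$. Finally,

$$\frac{\langle X\rangle}{(xy)^{3/2}\cosh a}\le\frac{C\tau}{x^2y},\qquad \frac{\tau(1\wedge\tau^2)}{x^2y}\le C\frac{x\wedge1}{(y\wedge1)^4}.$$

For the last inequality, bound the numerator by $\tau^3$ if $x\le1$ and by $\tau$ if $x\ge1$.

(c) Here $z=\sinh(\varepsilon|\xi|/2)/s$, so $\Gamma-1\ge\cosh(\varepsilon\xi/2)-1\ge\varepsilon^2\xi^2/8$. This gives the upper bound. For the lower bound, restrict to $s\ge1/2$ and use $\Gamma-1\le(z^2+w^2)/2$.

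For the expansion put $Z=|\xi|/(2s)\ge|\xi|/2$, so that $z\ge\varepsilon Z$. If $\varepsilon Z>1$, both $(\Gamma-1)/\varepsilon^2$ and $Z^2/2$ are at least $\max(0.4\,\varepsilon^{-2},\xi^2/8)$. Both integrands are then $O(\varepsilon^2e^{-\xi^2/16})$.

Suppose $\varepsilon Z\le1$. Then $z=\varepsilon Z+O(\varepsilon^3Z^3)$, and

$$\frac{\Gamma-1}{\varepsilon^2}=\frac{Z^2}2+O(\varepsilon^2(1+Z^4)),\qquad \frac{\Gamma-1}{\varepsilon^2}\ge0.4Z^2 .$$

By (8),

$$X=1+\mu^2-2\mu(1-\mu)\,\mathbf p\cdot(\omega+\omega')+O(|\mathbf p|^2+w^2).$$

This is Taylor's formula for $|\mathbf p|\le1/2$, and it is trivial otherwise. We have $\langle|\mathbf p|^2\rangle\le C(z^2+\varepsilon^2)$. Averaging in $\psi$ removes $\mathbf p_\perp$ from the linear term, and

$$|\mathbf Q\cdot(\omega+\omega')|=(1+\mu)|\Delta|\le2z|\mathbf Q|.$$

Therefore $\langle X\rangle=1+\mu^2+O(\varepsilon^2(1+Z^2))$. The two integrands differ by at most $C\varepsilon^2(1+Z^4)e^{-0.4Z^2}\le C\varepsilon^2e^{-\xi^2/16}$.

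(d) Gaussian integration gives $\int\xi^2K=\frac34\int_{-1}^1(1-\mu)(1+\mu^2)d\mu=2$. For the lower bound on $K$, restrict the integral to $1-s\le1/(2+2\xi^2)$. ∎

Now consider the truncated kernel. The exponential inside the integral in (4) is at most $e^{-|x-y|/2}$. It is bounded below on bounded sets, because $|x-y|\le q$. Also $\int_{-1}^1d\mu/q=2/(x\vee y)$. Hence

$$b\,e^{-x\wedge y}\le C\Phi\,x^{-3},\qquad \nu(x)\le C(1\wedge\sqrt x),\qquad b\asymp\Phi\,x^{-3}\ \text{ for }x,y\le1. \tag{9}$$

## 3. Lyapunov functionals and existence

In this section we use only that $b\ge0$ is symmetric and continuous, and that

$$\sup\nu<\infty,\qquad b(x,y)e^{-x}\le C\frac{x\wedge1}{(y\wedge1)^4}\quad(x\le y). \tag{10}$$

Both kernels satisfy this, by Lemma 3 and (9). In particular, if $x\vee y\ge\delta$,

$$|R(x,y)|\le C_\delta(x\wedge y\wedge1),\qquad P(x,y)\le C_\delta(x\wedge y\wedge1)\,y^2e^{-(y-x)_+}. \tag{11}$$

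Testing (5) with $C_c^1((0,\infty))$ shows that

$$\partial_tv_t=a_tv_t+S_t\,dx,\qquad a_t(x)=\int R(x,y)v_t(dy)-\nu(x),\qquad S_t(x)=\int P(y,x)v_t(dy). \tag{12}$$

On each $[\delta,\infty)$ the right side is bounded in total variation, so $v_t$ is Lipschitz in $t$ there. By (11), small values of $y$ contribute uniformly little to $a_t$ and $S_t$. Hence $a_t$ and $S_t$ are continuous in $t$, in the supremum and $L^1$ norms on $[\delta,\infty)$.

So $v_t$ is $C^1$ in total variation on $[\delta,\infty)$. By conservation of mass, (5) then holds at every time for all bounded Borel $\varphi$ that are constant near $0$. Duhamel's formula for (12) gives $v_t\ll dx+v_0$.

Since $R(x,y)\ge0$ for $x<y$,

$$\frac d{dt}u_t([0,r])\ge-\|\nu\|_\infty\,v_t((0,r]). \tag{13}$$

Integrating and letting $r\to0$ shows that $\alpha$ is nondecreasing.

Let $\sigma_t=v_t+x^2dx$ and $g_t=e^x\,dv_t/d\sigma_t\in[0,e^x]$. With $\tilde b=be^{-x-y}$, equation (12) reads

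$$\partial_tv(dx)=\sigma(dx)\int\tilde b(x,y)(g(y)-g(x))\,\sigma(dy).$$

By (10), both terms are absolutely integrable over $x\ge\delta$. Also

$$(g-\lambda)\sigma=(e^x-\lambda)(v-\pi_\lambda)\quad\text{on }\{x>\log_+\lambda\}. \tag{14}$$

Define

$$E_\lambda=\int_0^\infty(\pi_\lambda-v)_+\quad(0<\lambda\le1),\qquad E_\lambda=\int_{x>\log\lambda}(v-\pi_\lambda)_+\quad(\lambda>1),$$

$$\mathcal D_\lambda=\iint_{g(x)>\lambda\ge g(y)}\tilde b\,(g(x)-g(y))\,\sigma(dx)\sigma(dy),\qquad D_A=\iint_{(0,A]^2}\tilde b\,(g(x)-g(y))^2\sigma(dx)\sigma(dy).$$

**Lemma 4.** *Every solution satisfies $E_\lambda(t)+\int_0^t\mathcal D_\lambda\,ds=E_\lambda(0)$ for all $\lambda>0$. Consequently:*

(a) *$\|v_t-\pi_\lambda\|$ is nonincreasing for $0\le\lambda\le1$.*

(b) $v_t([2A,\infty))\le u_0((A,\infty))+\int_{2A}^\infty x^2(e^{x-A}-1)^{-1}dx$.

(c) $\int_0^\infty D_A\,dt\le2e^A(M+M_c)$.

*Proof.* Let $U=\{g>\lambda\}$. We apply the chain rule for the positive part to densities with respect to $dx+v_0$.

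If $\lambda>1$, then $U\subset(\log\lambda,\infty)$. By (14), $E_\lambda'=(\partial_tv)(U)$ for almost every $t$. The contribution of $U\times U$ cancels by antisymmetry, and what remains is $-\mathcal D_\lambda$.

If $\lambda\le1$, the derivative of $\int_{[\delta,\infty)}(\pi_\lambda-v)_+$ is $-(\partial_tv)(U^c\cap[\delta,\infty))$. The interaction with $U$ tends monotonically to $-\mathcal D_\lambda$ as $\delta\to0$. The interaction with $U^c\cap[\delta,\infty)$ cancels. On $U^c$ we have $g\le1$ and $\sigma\le e^x\pi_1dx$. So the remaining term is bounded by

$$\iint_{y<\delta\le x}b(x,y)\pi_1(x)\pi_1(y)\,dx\,dy\le C\int_0^\delta y^2dy\int_\delta^\infty\frac{\pi_1(x)}{(x\wedge1)^4}dx\le C\delta .$$

This proves the identity.

For (a), write $\|v_t-\pi_\lambda\|=2E_\lambda(t)+M-\alpha(t)-\int\pi_\lambda$, with $E_0=0$. For (b), take $\lambda=e^A$. For (c), use $E_\lambda(0)\le M+M_c$ and $\int_0^{e^A}\mathcal D_\lambda\,d\lambda\ge D_A/2$. ∎

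The bounds (b) and (c) do not depend on the kernel.

**Existence.** Replace $b$ by $b(x,y)\omega_j(x)\omega_j(y)$, where $\omega_j\in C_c((0,\infty))$, $0\le\omega_j\le1$, and $\omega_j=1$ on $[1/j,j]$. The coefficients in (12) are now bounded. Contraction in Duhamel's formula gives a nonnegative local solution $u^j$. It is global because mass is conserved.

By Lemma 4(b), the measures $u^j_t$ are tight, uniformly in $j$ and $t$. For each admissible $\varphi$, the right side of (5) is bounded uniformly in $j$. Hence a subsequence converges narrowly, locally uniformly in time.

By (10) and (11), the functions $\mathcal L\varphi(x)$ and $R(x,y)(\varphi(x)-\varphi(y))$, extended by zero to the axes, are bounded and continuous. Their truncated versions converge to them boundedly and locally uniformly on $[0,\infty)$ and $[0,\infty)^2$. So the limit satisfies (5).

## 4. Photons cannot accumulate at small positive energies

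### 4.1. A general estimate

Fix a smooth function $\chi$ with $\chi=1$ on $[0,1]$, $\chi'<0$ on $(1,4)$ and $\chi=0$ on $[4,\infty)$. Put $\chi_r(x)=\chi(x/r)$.

We use a length scale $\ell$ and a weight $\kappa$:

* for the exact kernel, $\ell(x)=\varepsilon x$ and $\kappa(x)=\varepsilon^2x^2$;
* for the truncated kernel, $\ell(x)=\sqrt2\,h\,x^{3/2}$ and $\kappa(x)=x^{3/2}$, with a small fixed $h>0$.

Let $d(x,y)=|\int_x^y dx'/\ell(x')|$. In Section 4.2 we find $r_0<1/e$, constants $C,c_1>0$, and numbers $e_j\ge0$ with $\sum_je_j\le c_1/4$, such that the following hold for $y,r\le r_0$.

* **(H0)** $\ell(y)\le Cy$ and $\kappa(y)\nu(y)\le Cy^2$. If $d(x,y)\le3$, then $C^{-1}\le x/y\le C$.
* **(H1)** If $x<y$, $2\le d(x,y)\le3$ and $d(y,y')\le1$, then $\kappa(y)R(x,y')\ge c_1$.
* **(H2)** If $x'<x<y$ and $2\le d(x,y)\le3$, then
$$\kappa(y)R(x',x)\le C\kappa(y)R(x',y)+e_{\lfloor d(x',y)\rfloor}.$$
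* **(H3)** $\mathcal L\chi_r\ge-C$ on $(0,\infty)$.

Condition (H2) says that photons which drain a seed at $x$ also draw flux from $y$, up to a small error.

**Proposition 5.** *Under these conditions, for $r\le r_0/4$ and $t\ge0$,*

$$\Big(\int_t^{t+1}v_s((r/2,r])^2ds\Big)^{1/2}\le C\,\frac{r\sqrt{\kappa(r)}}{\ell(r)}\log\frac1r .$$

*The constant depends only on those in (H0)–(H3) and on an upper bound for $M$.*

The factor $r\sqrt{\kappa(r)}/\ell(r)$ equals $r$ for the exact kernel and $Cr^{1/4}$ for the truncated one. Summing over dyadic intervals therefore gives (6).

*Proof.* **Step 1: the flux.** The stimulated flux through $a$ is

$$J(a)=\iint_{x\le a<y}R(x,y)\,v(dx)v(dy)\ge0 .$$

For smooth $\varphi$, the quadratic term in (5) equals $-\int\varphi'J$. Taking $\varphi=\chi_a$ and using (H3) gives

$$\int_t^{t+1}\int_{3a/2}^{3a}J(y)\,dy\,ds\le Ca\qquad(a\le r_0).$$

Since $y\kappa(y)/\ell(y)$ is a multiple of a positive power of $y$, dyadic summation yields

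$$\int_t^{t+1}\mathcal J\,ds\le C\frac{r\kappa(r)}{\ell(r)}\log^2r,\qquad\text{where }\ \mathcal J=\int_0^{4r}\frac{\kappa(y)}{\ell(y)}(\log y)^2J(y)\,dy. \tag{15}$$

**Step 2: growth of the seed.** Let $W(a)=\exp\big(-1/((a-2)(3-a))\big)$ on $(2,3)$, and $W=0$ elsewhere. For $y\le4r$ define

$$L(y)=\int_{x<y}W(d(x,y))\,v(dx),\qquad m(y)=v(\{y':d(y,y')\le1\}),$$

$$Y(y)=\kappa(y)\int_{x<y,\ d(x,y)\ge2}R(x,y)\,v(dx),\qquad V(y)=\int_{x<y}e_{\lfloor d(x,y)\rfloor}\,v(dx).$$

By (H1), $L\le CY$. By (H0), $\kappa(y)\le C\int_x^y\kappa/\ell$ whenever $x<y$ and $d(x,y)\ge2$. So Fubini's theorem gives

$$\int_{(0,4r]}(L+Y)\,dv\le C\mathcal J. \tag{16}$$

Now differentiate $L(y)$ using (12). In the gain terms keep only sources $y'$ with $d(y,y')\le1$. For $x<y'$ we have

$$P(y',x)=\frac{x^2R(x,y')}{1-e^{x-y'}}\ge\frac{x^2R(x,y')}{y'-x}.$$

For the sources we keep, (H0) gives a constant $c_2>0$ with

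$$\int_{x<y}W(d(x,y))\frac{x^2}{y'-x}\,dx\ge c_2y^2 .$$

Apply (H1) to the gains, (H2) to the stimulated loss, and (H0) to the spontaneous loss. This gives

$$\kappa\,\partial_tL\ge c_1m\,(L+c_2y^2)-(CY+V)L-Cy^2L .$$

Hence $\Psi=\log\big(1+L/(c_2y^2)\big)$ satisfies

$$\kappa\,\partial_t\Psi\ge c_1m-V-C(L+Y). \tag{17}$$

We also need bounds on $\Psi$ itself. Clearly $0\le\Psi\le C\log(1/y)$, and $\kappa\nu\Psi\le CL$ by (H0). Considering $W\ge y^2$ and $W\le y^2$ separately, we find

$$|W'|\le W\log^2W\le4(\log y)^2(W+y^2).$$

So $\ell\,|\partial_yL|\le4(\log y)^2(L+My^2)$, and therefore $|\partial_y\Psi|\le C(\log y)^2/\ell(y)$.

**Step 3: the functional.** For $0<r'<r$ let $\omega=\chi_r(1-\chi_{r'})$ and $\psi=\omega\kappa\Psi$. Since $|\omega'|\le C/y$, we have, uniformly in $r'$,

$$0\le\psi\le C\kappa(r)\log\frac1r,\qquad |\partial_y\psi|\le C\frac{\kappa(y)}{\ell(y)}(\log y)^2\,\mathbf 1_{y\le4r},\qquad \mathcal L\psi\ge-\nu\psi\ge-C\omega L.$$

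Both $\psi$ and $v$ are $C^1$ in time on the support of $\omega$. By (5), (16) and (17),

$$\frac d{dt}\int\psi\,dv\ge\int\omega\,(c_1m-V)\,dv-C\mathcal J .$$

Integrate in time and let $r'\to0$; the functions $m$ and $V$ are bounded. Using (15) and $\ell(r)\le Cr$, we get

$$\int_t^{t+1}\int\chi_r\,(c_1m-V)\,dv\,ds\le C\frac{r\kappa(r)}{\ell(r)}\log^2r. \tag{18}$$

**Step 4: absorbing $V$.** For $a\le4r$ and $i\ge0$, let $m_i$ be the $v$-mass of the cell $\{x\le a:i\le d(x,a)<i+1\}$. Then

$$\int_{(0,a]}m\,dv\ge\sum_im_i^2,\qquad \int_{(0,a]}V\,dv\le\sum_je_j\sum_im_i(m_{i+j}+m_{i+j+1})\le\frac{c_1}2\sum_im_i^2 .$$

Since $\chi_r$ is an average of the indicators of such intervals $(0,a]$,

$$\int\chi_r(c_1m-V)\,dv\ge\frac{c_1}2\int_{(0,r]}m\,dv .$$

Finally take $a=r$. At most $Cr/\ell(r)$ cells meet $(r/2,r]$. By Cauchy–Schwarz,

$$v((r/2,r])^2\le\frac{Cr}{\ell(r)}\int_{(0,r]}m\,dv .$$

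Together with (18), this proves the proposition. ∎

### 4.2. Verification of the hypotheses

**The exact kernel.** Take $r_0=e^{-\varepsilon_0}/8$. All constants below are uniform in $\varepsilon\le\varepsilon_0$. We have $d(x,y)=\varepsilon^{-1}|\log(y/x)|$, and (H0) follows from Lemma 3(a).

For $x<y\le1$ and $\xi=d(x,y)$, formula (7) gives

$$\kappa(y)R(x,y)\asymp e^{3\varepsilon\xi/2}\,\frac{1-e^{-\varepsilon\xi}}\varepsilon\,K_\varepsilon(x,y).$$

By Lemma 3(c), this is at most $Ce^{-\xi}$, and it is at least $c_B>0$ for $1\le\xi\le B$. Taking $B=4$ gives (H1).

For (H2), take $e_j=C'e^{-j}\mathbf 1_{j\ge B}$, with the integer $B$ so large that $\sum e_j\le c_1/4$. If $d(x',y)\ge B$, the term $e_j$ bounds the left side of (H2). Otherwise the left side is bounded above, while $\kappa(y)R(x',y)\ge c_B$.

For (H3), note that $\mathcal L\chi_r(x)\ge0$ when $x\ge4r$. Let $x<4r\le1/2$. By Lemma 3(b), $\int_1^\infty P(x,y)dy\le C$. For $y=xe^{\varepsilon\xi}\le1$, Lemma 3(c) and Taylor's formula give

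$$P(x,y)\,dy=\varepsilon^{-2}\big(K(\xi)+O(\varepsilon e^{-|\xi|})\big)d\xi,\qquad \chi_r(y)-\chi_r(x)=\varepsilon\xi\,x\chi_r'(x)+O(\varepsilon^2\xi^2),$$

uniformly in $r$. The range of $\xi$ contains $(-\infty,\varepsilon^{-1}\log2]$, and $K$ is even. So the term of order $\varepsilon^{-1}$ cancels up to a Gaussian tail. This proves (H3).

**The truncated kernel.** Conditions (H0) and (H3) follow from (9) when $r_0$ is small. We have

$$\varsigma(x,y)=h\,d(x,y)\,\frac{\sqrt x+\sqrt y}{\sqrt{2(x+y)}} .$$

The last factor lies in $[2^{-1/2},1]$ and tends to $1$ as $x/y\to1$. In particular $hd\le\sqrt2\rho$ on the support of $\Phi$ near the origin.

Given $h\le\rho/10$, choose $r_0$ so small that any $x,y\le2r_0$ with $hd(x,y)\le2\rho$ satisfy $1/2\le x/y\le2$ and $|\varsigma-hd|\le h/2$. For such $x<y$, (9) gives

$$\kappa(y)R(x,y)\asymp\varsigma\,\Phi_0(\varsigma),$$

with constants independent of $h$. For small $h$, (H1) follows with $c_1=ch$.

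In (H2), the left side vanishes unless $d(x',y)\le\rho/h+4$. There are two cases.

* If $d(x',y)\le\rho/h-1$, then $\varsigma(x',y)\in[h,\rho-h]$. So $\kappa(y)R(x',y)\ge c(h)>0$, and (H2) holds with a constant depending on $h$.
* Otherwise $\varsigma(x',x)\ge\rho-5h$. The left side is then $o(h)$, because $\Phi_0(\rho)=\Phi_0'(\rho)=0$. This case involves at most six values of $\lfloor d(x',y)\rfloor$.

So we may take $\sum e_j=o(h)$. This is at most $c_1/4$ once $h$ is small, and the proof of (6) is complete.

## 5. Proof of Theorem 1

Existence and parts 1 and 2 have been proved.

We record a consequence of the dissipation. Divide $I=[1/A,A]$ into intervals $I_j$ of equal length $h$. Suppose that $b\ge b_0>0$ for $x,y\in I$ with $|x-y|\le2h$. Let $\bar g$ be the step function whose value $\bar g_j$ on $I_j$ is the Lebesgue average of $g$ there. Since $\sigma\ge A^{-2}dx$ on $I$, Jensen's inequality on $I_j\times I_j$ and $I_j\times I_{j+1}$ gives

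$$h\int_I(g-\bar g)^2d\sigma+h^2\sum_j(\bar g_{j+1}-\bar g_j)^2\le\frac{C_A}{b_0}D_A. \tag{19}$$

**Part 3.** By (6), the integral of $\int x^{-1/8}v_t(dx)$ over $t\in[i,i+1]$ is bounded uniformly in $i$. By Lemma 4(c), $\sum_{A\in\mathbb N}e^{-2A}D_A$ is integrable on $(0,\infty)$. Chebyshev's inequality gives times $t_i\in[i,i+1]$ such that

$$\sup_i\int x^{-1/8}v_{t_i}(dx)<\infty,\qquad D_A(t_i)\to0\quad\text{for every }A. \tag{20}$$

Both kernels are continuous and positive on the diagonal. So (19) applies for each $A$, with fixed $h$ and $b_0$. Along a diagonal subsequence there is therefore a constant $\lambda\ge0$ such that

$$\int_{[1/A,A]}|g_{t_i}-\lambda|\,d\sigma_{t_i}\to0\quad\text{for all }A.$$

Since $g\le e^x$, we have $\lambda\le1$. By (14), $v_{t_i}\to\pi_\lambda$ in total variation on compact subsets of $(0,\infty)$.

The first bound in (20) controls the mass near $0$, and Lemma 4(b) controls it near infinity. Hence $\|v_{t_i}-\pi_\lambda\|\to0$. Lemma 4(a) upgrades this to $\|v_t-\pi_\lambda\|\to0$ as $t\to\infty$. Conservation of mass gives $\alpha(t)\to M-\int\pi_\lambda$.

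If $v_0\ne0$, Duhamel's formula shows that $v_t$ has a nonzero absolutely continuous part for $t>0$. Then $E_1(t)<M_c$. Since $E_1$ is nonincreasing, the limit $\pi_\lambda$ is not zero.

**Part 4.** If $M>M_c$, then $\alpha(t)\to\alpha_\infty\ge M-M_c>0$.

**Part 5.** By (13), $u_t([0,r])\ge me^{-\|\nu\|_\infty}$ for $t\le1$. By part 1 and (6),

$$\alpha(1)\ge\int_0^1\alpha\,dt\ge me^{-\|\nu\|_\infty}-Cr^\gamma\log\frac1r .$$

This is positive for small $r$. ∎

## 6. The flux at a contact point

From now on $b=b_\varepsilon$. For a measure $u^\varepsilon$, put

$$N_\varepsilon^+(x)=u^\varepsilon([0,x]),\qquad N_\varepsilon^-(x)=u^\varepsilon([0,x)).$$

Let $F_\varepsilon^+(x)$ and $F_\varepsilon^-(x)$ be the right side of (5) for $\varphi=\mathbf 1_{[0,x]}$ and $\varphi=\mathbf 1_{[0,x)}$ respectively. Along a solution, $\partial_tN^\pm_\varepsilon=F^\pm_\varepsilon$ for every $x>0$. Define

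$$\mathcal F\phi=x^2\phi''+(x^2-2x)\phi'+(\phi')^2 .$$

The next lemma needs no bound on the measures other than their mass.

**Lemma 6.** *Let $\varepsilon\to0$ along a sequence, and let $u^\varepsilon\ge0$ have bounded mass. Let $x_\varepsilon\to x_*>0$, and let $\phi_\varepsilon\to\phi$ in $C^2(U)$, where $U$ is a neighbourhood of $x_*$.*

(+) *If $N_\varepsilon^+-\phi_\varepsilon$ attains its maximum over $U$ at $x_\varepsilon$, then $\phi'(x_*)\ge0$ and $\limsup F^+_\varepsilon(x_\varepsilon)\le\mathcal F\phi(x_*)$.*

(−) *If $N_\varepsilon^--\phi_\varepsilon$ attains its minimum over $U$ at $x_\varepsilon$, then $\liminf F^-_\varepsilon(x_\varepsilon)\ge\mathcal F\phi(x_*)$.*

*Proof.* We treat both signs together. Let $\Lambda=\log(1/\varepsilon)$.

**Step 1: long jumps.** Only pairs $x\le x_\varepsilon\le y$ contribute to the flux. If $\log(y/x)>\varepsilon\Lambda$, then

$$\varpi\le e^{-\varepsilon\Lambda/2}+C\varepsilon^2\le e^{-\varepsilon\Lambda/3}$$

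for small $\varepsilon$. By Lemma 3(b), these pairs contribute $O(\varepsilon^{-3}e^{-\Lambda^2/36})=o(1)$ to both terms of (5). We discard them.

**Step 2: rescaling.** For $|\xi|\le\Lambda$ put

$$H(\xi)=\frac{N_\varepsilon^\pm(x_\varepsilon e^{\varepsilon\xi})-N^\pm_\varepsilon(x_\varepsilon)}\varepsilon,\qquad H_0(\xi)=\frac{\phi_\varepsilon(x_\varepsilon e^{\varepsilon\xi})-\phi_\varepsilon(x_\varepsilon)}\varepsilon,\qquad \mathcal E=\int_{-\Lambda}^\Lambda K\,|H-H_0|\,d\xi .$$

The function $H$ is nondecreasing, with $H(0)=0$ and $|H|\le C/\varepsilon$. The contact condition says that $\pm(H-H_0)\le0$. Uniformly in $|\xi|\le\Lambda$,

$$H_0(\xi)=q_\varepsilon\xi+\tfrac\varepsilon2(q'+o(1))\xi^2,$$

where

$$q_\varepsilon\to q=x_*\phi'(x_*),\qquad q'=x_*\phi'(x_*)+x_*^2\phi''(x_*).$$

In case (+) we have $0\le H\le H_0$ for $\xi>0$, which gives $q\ge0$. In case (−) we have $H_0\le H\le0$ for $\xi<0$. In either case,

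$$|H(\xi)|\le C|\xi|\quad\text{on one of the two sides of }0. \tag{21}$$

An atom of $dH$ at $0$ is counted on the left in case (+), and on the right in case (−). So it never lies on the side given by (21).

**Step 3: the linear term.** Consider a jump from $x$ to $y=xe^{\varepsilon h}$ that crosses $x_\varepsilon$, with $|h|\le\Lambda$. Then $y-x=\varepsilon hx_\varepsilon+O(\varepsilon^2h^2)$. With $\beta=(3-x_\varepsilon)/2$, Lemma 3(c) gives

$$P(x,y)\,dy=\varepsilon^{-2}K_\varepsilon\,e^{3\varepsilon h/2+(x-y)/2}dh=\varepsilon^{-2}\big[K(h)(1+\varepsilon\beta h)+O(\varepsilon^2e^{-|h|})\big]dh .$$

For almost every $h$, the mass that such a jump carries across $x_\varepsilon$, counted positively to the left, is $\varepsilon H(-h)$. So the linear part of the flux is

$$\frac1\varepsilon\int_{-\Lambda}^\Lambda K(\xi)(1-\varepsilon\beta\xi)H(\xi)\,d\xi+O(\mathcal R),\qquad \mathcal R=\int_{-\Lambda}^\Lambda e^{-|\xi|}\,\varepsilon|H|\,d\xi\le C .$$

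With $H_0$ in place of $H$, the first term converges to $q'-(3-x_*)q$, by Lemma 3(d). Since $H-H_0$ has a sign and $\varepsilon\Lambda\to0$, the linear part equals

$$x_*^2\phi''(x_*)+(x_*^2-2x_*)\phi'(x_*)\mp(1+o(1))\frac{\mathcal E}\varepsilon+O(\mathcal R)+o(1). \tag{22}$$

**Step 4: the quadratic term.** This term is

$$\mathcal Q=\iint\varepsilon^2R(x_\varepsilon e^{\varepsilon\xi},x_\varepsilon e^{\varepsilon\xi'})\,dH(\xi)\,dH(\xi'),$$

taken over $\xi$ on the left and $\xi'$ on the right, with $h=\xi'-\xi\le\Lambda$. By (7) and Lemma 3(c), the integrand converges locally uniformly to $x_*^{-2}hK(h)$. Since $h=|\xi|+|\xi'|$, it is bounded by

$$Che^{-h^2/8}\le C(1+|\xi|)e^{-\xi^2/8}\,(1+|\xi'|)e^{-\xi'^2/8}. \tag{23}$$

Let $B_{\rm l}$ and $B_{\rm r}$ be the integrals of $(1+|\xi|)^2e^{-\xi^2/8}$ against $dH$ over the left and right halves of $[-\Lambda,\Lambda]$. Integrate by parts. The boundary terms at $\pm\Lambda$ are $O(\varepsilon^{-1}\Lambda^2e^{-\Lambda^2/8})=o(1)$. So each of $B_{\rm l},B_{\rm r}$ is at most

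$$o(1)+C\int(1+|\xi|)^3e^{-\xi^2/8}|H|\,d\xi,$$

with the integral taken over the corresponding half.

By Lemma 3(d), this is at most $C(1+\Lambda^5\mathcal E)$. On the side given by (21), it is at most $C$. Therefore

$$0\le\mathcal Q\le CB_{\rm l}B_{\rm r}\le C(1+\Lambda^5\mathcal E). \tag{24}$$

The bound is linear in $\mathcal E$, and $\Lambda^5=o(1/\varepsilon)$.

**Step 5: conclusion.** By (22) and (24),

$$F_\varepsilon^\pm(x_\varepsilon)=\mp(1+o(1))\,\mathcal E/\varepsilon+O(1).$$

Along any subsequence with $\mathcal E/\varepsilon\to\infty$, the claim follows at once. So we may assume that $\mathcal E=O(\varepsilon)$.

Then $H\to q\xi$ in $L^1_{\rm loc}$, and hence locally uniformly, by monotonicity. Dominated convergence gives $\mathcal R\to0$. Also $B_{\rm l}$ and $B_{\rm r}$ are bounded. So (23) shows that the part of $\mathcal Q$ outside $[-B,B]^2$ is $O(1/B)$. Consequently

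$$\mathcal Q\to\frac{q^2}{x_*^2}\int_0^\infty h^2K(h)\,dh=\phi'(x_*)^2 .$$

Thus $F^\pm_\varepsilon(x_\varepsilon)=\mathcal F\phi(x_*)\mp\mathcal E/\varepsilon+o(1)$. Since $\mathcal E\ge0$, the lemma follows. ∎

## 7. Proof of Theorem 2

Let $M=\int n_0$, and let $M_\varepsilon\to M$ be the mass of $u^\varepsilon$. Put

$$N(t,x)=\bar u_t([0,x])=M-\int_x^\infty n_t .$$

By the facts quoted before Theorem 2, $\partial_tN=\mathcal FN$ on $(0,\infty)^2$. For each $T$, the function $N$ is uniformly continuous on $[0,T]\times[0,\infty)$, and it tends to $M$ as $x\to\infty$, uniformly in $t\le T$. Since $N(0,\cdot)$ is continuous and vanishes at $0$, we have $N_\varepsilon^\pm(0,\cdot)\to N(0,\cdot)$ uniformly.

**Step 1: convergence for $x>0$.** Fix $T,\delta>0$. Choose $\tau>0$ so that $\tilde N(t,x)=N(t+\tau,x)$ is within $\delta$ of $N$ for $t\le T$. Write $\tilde n=\partial_x\tilde N\ge0$. By Lemma 4(b), there is $A$ such that, for small $\varepsilon$ and $t\le T$,

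$$|N_\varepsilon^\pm-\tilde N|\le2\delta\quad\text{if }t=0\text{ or }x\ge A/2. \tag{25}$$

For $\eta>0$ define on $[0,T]\times(0,A]$ the barriers

$$\phi^\pm=\tilde N\pm\eta\big(\log(A/x)+4t\big).$$

A direct computation gives

$$\partial_t\phi^\pm-\mathcal F\phi^\pm=\pm\eta(1+x)+\tilde n^2-(\tilde n\mp\eta/x)^2. \tag{26}$$

For the lower sign, this is at most $-\eta$. For the upper sign, it is at least $\eta$ wherever $\partial_x\phi^+=\tilde n-\eta/x\ge0$.

We claim that $N_\varepsilon^+\le\phi^++3\delta$ for all small $\varepsilon$. Suppose this fails along a sequence. The function $N_\varepsilon^+-\phi^+$ is upper semicontinuous and tends to $-\infty$ as $x\to0$. So it attains a maximum, larger than $3\delta$, at some point $(t_\varepsilon,x_\varepsilon)$.

By (25), $t_\varepsilon>0$ and $x_\varepsilon<A/2$. Also $\eta\log(A/x_\varepsilon)\le M_\varepsilon$. Thus a subsequence converges to a point $(t_*,x_*)$ with $0<x_*<A$. Maximality in time gives

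$$\partial_t\phi^+(t_\varepsilon,x_\varepsilon)\le F^+_\varepsilon(t_\varepsilon,x_\varepsilon).$$

Lemma 6 now yields $\partial_x\phi^+\ge0$ and $\partial_t\phi^+\le\mathcal F\phi^+$ at $(t_*,x_*)$. This contradicts (26).

The same argument at a minimum of the lower semicontinuous function $N_\varepsilon^--\phi^-$ gives $N_\varepsilon^-\ge\phi^--3\delta$. Now let $\varepsilon\to0$, then $\eta\to0$, then $\delta\to0$. Since $N_\varepsilon^-\le N_\varepsilon^+$, we conclude that $N^\pm_\varepsilon\to N$ uniformly on $[0,T]\times[r,\infty)$, for every $r>0$.

**Step 2: the condensate.** Let $\alpha_\varepsilon(t)=u_t^\varepsilon(\{0\})$. Estimate (6) is uniform in $\varepsilon$, so

$$\|N_\varepsilon^+(\cdot,r)-\alpha_\varepsilon\|_{L^2(0,T)}\le C_T\,r\log(1/r).$$

Letting $\varepsilon\to0$ and then $r\to0$ shows that $\alpha_\varepsilon\to N(\cdot,0)$ in $L^2(0,T)$, for every $T$.

The functions $\alpha_\varepsilon$ are nonnegative and nondecreasing. Their limit is continuous and vanishes at $t=0$. Hence the convergence is locally uniform on $[0,\infty)$.

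For $x\le r$ we have $\alpha_\varepsilon(t)\le N^+_\varepsilon(t,x)\le N_\varepsilon^+(t,r)$. Therefore

$$N_\varepsilon^+\to N\quad\text{uniformly on }[0,T]\times[0,\infty). \tag{27}$$

**Step 3: total variation.** Fix $I=[1/A,A]$. Consider any sequence $\varepsilon\to0$ and times $t_\varepsilon\to t\in[0,T]$ at which the dissipation $D_A$ of $u^\varepsilon$ stays bounded. We show that $v^\varepsilon_{t_\varepsilon}\to n_t$ in total variation on $I$. Below, $v,g,\sigma$ refer to $u^\varepsilon_{t_\varepsilon}$.

By Lemma 3(c), (19) applies with $h\asymp\varepsilon$ and $b_0\asymp\varepsilon^{-3}$. It gives

$$\int_I(g-\bar g)^2d\sigma\le C\varepsilon^2,\qquad |\bar g(x)-\bar g(y)|^2\le C(|x-y|+\varepsilon).$$

Also $0\le\bar g\le e^A$. So every subsequence has a further subsequence along which $\bar g$ converges uniformly to a continuous function $g_*$. Along it,

$$(e^x-g_*)\,v-g_*x^2dx=(g-g_*)\,\sigma\to0\quad\text{in total variation on }I. \tag{28}$$

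By (27), $v\to n_t$ narrowly on $I$, so $(e^x-g_*)n_t=g_*x^2$. It follows that

$$e^x-g_*=\frac{e^xx^2}{x^2+n_t}\ge c>0\quad\text{on }I.$$

Now (28) says that $(e^x-g_*)(v-n_t)\to0$ in total variation. This proves the assertion.

By Lemma 4(c), the set of times at which $D_A>B$ has measure at most $C_A/B$, uniformly in $\varepsilon$. So the total variation of $v^\varepsilon_t-n_t$ on $I$ tends to $0$ in measure on $[0,T]$, and it is bounded. By (27), the mass of $v_t^\varepsilon$ outside $I$ is uniformly small when $A$ is large and $\varepsilon$ is small. Together with Step 2, this gives

$$\int_0^T\|u^\varepsilon_t-\bar u_t\|\,dt\to0\quad\text{for every }T. \tag{29}$$

**Step 4: all times.** Let $\pi_\lambda=\lim_{t\to\infty}n_t$. Given $\delta>0$, choose $T$ such that $\|n_t-\pi_\lambda\|\le\delta$ for $t\ge T$. By (29), for small $\varepsilon$ there is $t_\varepsilon\in[T,T+1]$ with $\|v^\varepsilon_{t_\varepsilon}-\pi_\lambda\|\le2\delta$. By Lemma 4(a), this bound persists at all later times. Conservation of mass then gives

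$$\sup_{t\ge T+1}\|u^\varepsilon_t-\bar u_t\|\le6\delta+|M_\varepsilon-M| .$$

Combining this with (27) and (29) on $[0,T+2]$ proves the theorem. ∎

## References

[BILLP] J. Ballew, G. Iyer, C. D. Levermore, H. Liu, R. L. Pego, Global dynamics and photon loss in the Kompaneets equation, *SIAM J. Math. Anal.* 55 (2023); arXiv:2208.09755.

[BS] G. Barles, P. E. Souganidis, Convergence of approximation schemes for fully nonlinear second order equations, *Asymptotic Anal.* 4 (1991).

[CE] E. Cortés, M. Escobedo, On a Boltzmann equation for Compton scattering from non relativistic electrons at low density, *J. Stat. Phys.* 175 (2019); arXiv:1808.04607.

[CHR] J. A. Carrillo, K. Hopf, J. L. Rodrigo, On the singularity formation and relaxation to equilibrium in 1D Fokker–Planck model with superlinear drift, *Adv. Math.* 360 (2020).

[CN] M. Chane-Yook, A. Nouri, On a quantum kinetic equation linked to the Compton effect, *Transport Theory Statist. Phys.* 33 (2004).

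[EHV] M. Escobedo, M. A. Herrero, J. J. L. Velázquez, A nonlinear Fokker–Planck equation modelling the approach to thermal equilibrium in a homogeneous plasma, *Trans. Amer. Math. Soc.* 350 (1998).

[EM] M. Escobedo, S. Mischler, On a quantum Boltzmann equation for a gas of photons, *J. Math. Pures Appl.* 80 (2001).

[EMV] M. Escobedo, S. Mischler, J. J. L. Velázquez, Asymptotic description of Dirac mass formation in kinetic equations for quantum particles, *J. Differential Equations* 202 (2004).

[EV] M. Escobedo, J. J. L. Velázquez, Finite time blow-up and condensation for the bosonic Nordheim equation, *Invent. Math.* 200 (2015).

[FN] E. Ferrari, A. Nouri, On the Cauchy problem for a quantum kinetic equation linked to the Compton effect, *Math. Comput. Modelling* 43 (2006), 838–853.

[K] A. S. Kompaneets, The establishment of thermal equilibrium between quanta and electrons, *Soviet Phys. JETP* 4 (1957).

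[LL] S. Luo, J.-G. Liu, Bose–Einstein condensation without an initial low-energy concentration assumption, arXiv:2609.01436.

[Lu] X. Lu, The Boltzmann equation for Bose–Einstein particles: condensation in finite time, *J. Stat. Phys.* 150 (2013).

[NP] D. I. Nagirner, J. Poutanen, Single Compton scattering, *Astrophys. Space Phys. Rev.* 9 (1994).

[ZL] Ya. B. Zel'dovich, E. V. Levich, Bose condensation and shock waves in photon spectra, *Soviet Phys. JETP* 28 (1969).
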